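# Poincaré duality for hyperbolic groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the C\*-algebra of a minimal hyperbolic groupoid is KK-dual to the C\*-algebra of its dual groupoid. This solves a problem of Nekrashevych. We also prove that the two algebras are stably isomorphic. Both results come from a duality theorem for hyperbolic dynamics of arbitrary rank, with explicit fundamental classes. It gives Poincaré duality for the boundary action of every infinite hyperbolic group, for boundary actions of cocompact lattices on affine buildings, and for Smale flows.

## 1. Introduction

Separable nuclear C\*-algebras $A,B$ are *dual in degree $d$* if there are $\delta\in KK_d(\mathbb C,A\otimes B)$ and $\Delta\in KK_d(A\otimes B,\mathbb C)$ with
$$\delta\otimes_B\Delta=\pm1_A,\qquad \delta\otimes_A\Delta=\pm1_B .$$
The signs depend on conventions, and we do not track them. Duality gives $K_i(B)\cong K^{i+d}(A)$. A groupoid C\*-algebra is isomorphic to its opposite, so for such algebras self-duality is Poincaré duality in the sense of Connes [C].

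### Previous results

Duality for hyperbolic dynamical systems has been proved in the following cases.

* Cuntz–Krieger algebras, by Kaminker and Putnam [KP], and a class of higher-rank graph algebras, by Popescu and Zacharias [PZ].
* $C(\partial\Gamma)\rtimes\Gamma$, by Emerson [E1], when $\Gamma$ is a torsion-free hyperbolic group and $\partial\Gamma$ has a continuous self-map without fixed points. The proof uses the Baum–Connes conjecture for amenable groupoids.
* The stable and unstable Ruelle algebras of an irreducible Smale space, by Kaminker, Putnam and Whittaker [KPW]. Work of Proietti and Yamashita [PY] then showed that these two algebras are isomorphic.
* Regular contracting self-similar actions, by reduction to Smale spaces [N3, B+].

Rennie, Robertson and Sims [RRS] sought a common geometric explanation through Cuntz–Pimsner algebras. They constructed $\delta$ in considerable generality but found no general construction of $\Delta$. Their method also needs duality for the coefficient algebra, which generally fails for Ruelle algebras [GWZ].

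Nekrashevych introduced hyperbolic groupoids $\mathfrak G$ and their duals $\mathfrak G^\top$. He proposed extending the theorems of [E1] and [KPW] "to all pairs of mutually dual hyperbolic groupoids" [N1, Introduction]. Emerson asked whether duality holds for Anosov flows [E1], and predicted it for cocompact groups acting on boundaries of affine buildings and symmetric spaces [E2].

### New results

In §2 we define a *hyperbolic pair of rank $d$* of étale groupoids by three topological axioms.

**Theorem A.** *Let $(G,H)$ be a hyperbolic pair of rank $d$, and put $A=C^*(G)$, $B=C^*(H)$.*

1. *$G$ and $H$ are amenable, and the explicit classes of §3 make $A$ and $B$ dual in degree $d$.*
2. *$K_0(A)$ and $K_1(A)$ are finitely generated and have equal rank, and $K_i(B)\cong K_{i+d+1}(A)$.*
3. *If $G$ is minimal and $G,H$ are effective, then $A$ and $B$ are Kirchberg algebras. If moreover $d$ is odd, they are stably isomorphic.*

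**Theorem B.** *Let $\mathfrak G$ be a minimal (Hausdorff) hyperbolic groupoid. Then $C^*(\mathfrak G)$ and $C^*(\mathfrak G^\top)$ are dual in degree one. They are stably isomorphic Kirchberg algebras with finitely generated K-theory. Without minimality, duality holds for the two Ruelle groupoids of every locally diagonal Smale quasi-flow.*

**Theorem C.**

1. *For every infinite hyperbolic group $\Gamma$, the algebra $C(\partial\Gamma)\rtimes\Gamma$ is self-dual in degree one.*
2. *Let $\Gamma$ act properly and cocompactly on a thick locally finite affine building, or on a symmetric space of noncompact type, of rank $d$, preserving types at infinity. Let $Z$ be the space of chambers at infinity. Then $C(Z)\rtimes\Gamma$ is self-dual in degree $d$. If $d$ is even, its $K_0$ and $K_1$ are isomorphic.*
3. *The weak stable and weak unstable groupoids of a Smale flow have C\*-algebras that are dual in degree one and KK-equivalent. This includes Anosov flows and nonsingular basic sets of Axiom A flows.*

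The dualities for Smale spaces and higher-rank graphs are also special cases. In smooth examples an abstract duality can be approached through Baum–Connes and duality for manifolds, as in the introduction of [E1]. Our proof of Theorem A(1) uses neither Baum–Connes, nor the UCT, nor Markov partitions. It does use hyperbolicity, so it does not cover the isometric crossed products treated in [RRS].

The class $\Delta$ lives on a Hilbert space of finite orbit segments. One algebra changes the past of a segment and the other changes its future. This generalises the left and right creation operators of [KP]. The class $\delta$ is the Thom class of the flow, as in [E1]. Asymptotic morphisms were used in higher rank in [PZ], and averaging along segments appears in [GM, RRS].

### Standard tools

Write $\mathcal K$ for the compact operators. For $k\in C_c(\mathbb R^d)$ put $k_\rho(\sigma)=\rho^{-d}k(\sigma/\rho)$, and let $\lambda(k)$ be convolution by $k$ on $L^2=L^2(\mathbb R^d)$.

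* **(T1)** For separable nuclear algebras, E-theory agrees with KK-theory, compatibly with products [CH].
* **(T2)** The asymptotic morphism $f\otimes k\mapsto f\lambda(k_\varepsilon)$, $\varepsilon\to0$, from $C_0(\mathbb R^d)\otimes C^*(\mathbb R^d)$ to $\mathcal K(L^2)$ is an E-equivalence. This is Bott periodicity [C, II.5 and II.B].
* **(T3)** For an amenable groupoid, the full and reduced algebras agree, are nuclear [AR], and satisfy the UCT [T]. Equivalent groupoids have Morita equivalent algebras [MRW].
* **(T4)** Dual UCT algebras have finitely generated K-theory [NP, Lemma 40]. Moreover $\delta\otimes_{A\otimes B}\Delta=\pm(\operatorname{rank}K_0(A)-\operatorname{rank}K_1(A))$, the supertrace of the identity on rational K-theory [E3].
* **(T5)** A minimal, effective, locally contracting étale groupoid has a simple purely infinite reduced algebra [AD]. UCT Kirchberg algebras with isomorphic K-groups are stably isomorphic (Kirchberg, Phillips [Ph]).

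## 2. Hyperbolic pairs

Groupoids are second countable, locally compact, Hausdorff and étale. We write $G_x=s^{-1}(x)$, and similarly for sets of units. *Bounded* means relatively compact. If $(b_n)$ is bounded, $a_n\sim b_n$ means $\operatorname{dist}(a_n,b_n)\to0$. This does not depend on the metric.

Consider the following data:

* groupoids $G$ and $H$ whose unit spaces have finite partitions $X=\bigsqcup_{i\in I}X_i$ and $Y=\bigsqcup_{i\in I}Y_i$ into nonempty open sets;
* an open subgroupoid $\Phi\subset G\times H$ with unit space $W=\bigsqcup_iX_i\times Y_i$;
* a continuous homomorphism $c:\Phi\to\mathbb R^d$, and a nonempty open convex cone $\mathcal C\subset\mathbb R^d\setminus\{0\}$.

Think of $W$ as a union of cross-sections of a flow, of $\Phi$ as the orbit segments between them, and of $c$ as elapsed time.

A sequence $\varphi_n\in\Phi$ is *long* if its endpoints $s(\varphi_n),r(\varphi_n)$ are bounded and $c(\varphi_n)/t_n$ stays in a compact subset of $\mathcal C$ for some $t_n\to\infty$.

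**Definition 2.1.** These data form a *hyperbolic pair of rank $d$* if the following hold.

**(H1)** The map $(s,r,c):\Phi\to W\times W\times\mathbb R^d$ is proper. There are a compact $W_0\subset W$ and $R_0>0$ such that, for all $w\in W$ and $\sigma\in\mathbb R^d$, some $\varphi\in\Phi_w$ has $r(\varphi)\in W_0$ and $|c(\varphi)-\sigma|\le R_0$.

**(H2)** If $(g,h)\in\Phi$ and one of $g,h$ is a unit, then so is the other.

**(H3)** Let $(g_n,h_n)$ be long.

* (a) Suppose $u_n\in G$ and $y_n\in Y$ are bounded, $s(u_n)=s(g_n)$ and $(r(u_n),y_n)\in W$. Then for large $n$ there is $(g_nu_n^{-1},h_n')\in\Phi$ with $s(h_n')=y_n$, and $r(h_n')\sim r(h_n)$.
* (b) Suppose $v_n\in H$ and $x_n\in X$ are bounded, $s(v_n)=r(h_n)$ and $(x_n,r(v_n))\in W$. Then for large $n$ there is $(g_n',v_nh_n)\in\Phi$ with $r(g_n')=x_n$, and $s(g_n')\sim s(g_n)$.

We call these arrows the *past modification* by $(u_n,y_n)$ and the *future modification* by $(v_n,x_n)$. Axiom (H3) says that changing one end of a long segment hardly moves the other end. The axioms are symmetric under $(G,H,c)\leftrightarrow(H,G,-c)$, so each statement about past modifications has a counterpart for future ones.

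We record three immediate consequences.

**(F1)** The local homeomorphisms $(g,h)\mapsto(g,s(h))$ and $(g,h)\mapsto(r(g),h)$ on $\Phi$ are injective by (H2), hence are open embeddings. In particular, modifications are unique. Also, if $\psi_n$ is bounded, $\psi_n'$ has the same $G$-component, and $s(\psi_n')\sim s(\psi_n)$, then $\psi_n'\sim\psi_n$.

**(F2)** The number of $\varphi\in\Phi_w$ with range in a given compact set and $c(\varphi)$ in a ball of radius $\rho\ge1$ is $O(\rho^d)$, uniformly in $w$ and the centre. Indeed, for $\rho=1$ any two such arrows differ by an element of a fixed compact set, which is covered by finitely many bisections.

**(F3)** Fix compact sets containing the endpoints and the modification data, and a compact $D\subset\mathcal C$. By (H3) there is $T$ such that modifications exist whenever $c(\varphi)\in[T,\infty)D$. For each $T'$, those with $c(\varphi)\in[T,T']D$ form a compact subset of $\Phi$, because their image under the relevant embedding in (F1) is compact.

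**Lemma 2.2.** *Let $\varphi_n$ be long, with past modifications $\varphi_n'$ by bounded data.*

1. *If $\psi_n\varphi_n$ is also long, its modification by the same data is $\psi_n'\varphi_n'$, where $s(\psi_n')\sim s(\psi_n)$, $r(\psi_n')\sim r(\psi_n)$, and $c(\psi_n')-c(\psi_n)=o(1+|c(\psi_n)|)$.*
2. *$c(\varphi_n')-c(\varphi_n)=o(|c(\varphi_n)|)$. In particular $\varphi_n'$ is long.*

*Proof.* (1) The two modifications have the same source, which defines $\psi_n'$. It has the same $G$-component as $\psi_n$, and (H3) gives the statements about endpoints. If $c(\psi_n)$ is bounded, then $\psi_n$ is bounded, and $\psi_n'\sim\psi_n$ by (F1).

In general, divide the line segment from $c(\varphi_n)$ to $c(\psi_n\varphi_n)$ into at most $1+|c(\psi_n)|$ steps of length at most one. For each interior division point, use (H1) to choose an arrow from $s(\varphi_n)$ to $W_0$ with $c$-value within $R_0$ of that point. By convexity, any choice of one such arrow for each $n$ is a long sequence. By the bounded case, the largest error in a single step tends to zero. Summing the errors proves (1).

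(2) Fix $\sigma_0\in\mathcal C$. Choose $\alpha_{n,m}$ from $s(\varphi_n)$ to $W_0$ with $|c(\alpha_{n,m})-m\sigma_0|\le R_0$. By (F3), for large $m$ their modifications exist and satisfy $|c(\alpha_{n,m}')|\le M_m$, independently of $n$. Let $m_n\to\infty$ so slowly that $m_n+M_{m_n}=o(|c(\varphi_n)|)$. Apply (1) to the long sequences $\alpha_{n,m_n}$ and $\varphi_n$. ∎

From now on we often suppress the index $n$.

**Lemma 2.3 (past and future commute).** *Let $\varphi=(g,h)$ be a long sequence, with past and future modifications $(gu^{-1},h')$ and $(g',vh)$ by bounded data. Suppose $\tilde u\sim u$, $\tilde v\sim v$, $s(\tilde u)=s(g')$ and $s(\tilde v)=r(h')$. Then $(g'\tilde u^{-1},\tilde vh')\in\Phi$ for large $n$.*

*Proof.* Let $c(\varphi)/t$ stay in a compact set $D_0\subset\mathcal C$, with compact neighbourhood $D\subset\mathcal C$. Take $T$ as in (F3), allowing endpoints in $W_0$, and so large that $D$ contains the $R_0/T$-neighbourhood of $D_0$. Put $N=\lfloor t/T\rfloor$. Applying (H1) at the points $lc(\varphi)/N$ gives a factorisation
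$$\varphi=\psi_N\cdots\psi_1,\qquad\psi_l=(g_l,h_l).$$
All the $\psi_l$ lie in a fixed compact set. Every initial or final product of $l$ factors has $c$-value in $[lT,\infty)D$.

Modify the past of each initial product and the future of each final product, and take successive quotients. We obtain arrows of $\Phi$
$$\psi_1'=(g_1u^{-1},h_1'),\quad\psi_l'=(g_l,h_l')\ \ (l>1),$$
$$\psi_N''=(g_N',vh_N),\quad\psi_l''=(g_l',h_l)\ \ (l<N),$$
with $h'=h_N'\cdots h_1'$ and $g'=g_N'\cdots g_1'$.

Let $l$ depend on $n$. If $l\to\infty$, then $\psi_l'\sim\psi_l$ by (H3) and (F1). If $l$ is bounded, then $\psi_l'$ is bounded by (F3). So all the $\psi_l'$ lie in one compact subset of $\Phi$. The same holds for the $\psi_l''$, and $\psi_l''\sim\psi_l$ if $N-l\to\infty$.

In $G\times H$, the arrow $(g'\tilde u^{-1},\tilde vh')$ is the product of
$$\chi_1=(g_1'\tilde u^{-1},h_1'),\qquad\chi_l=(g_l',h_l')\ \ (1<l<N),\qquad\chi_N=(g_N',\tilde vh_N').$$
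Suppose some $\chi_l\notin\Phi$ for infinitely many $n$. Along a subsequence, either $l\to\infty$ or $N-l\to\infty$. In the first case $\chi_l\sim\psi_l''$, and in the second $\chi_l\sim\psi_l'$. Both contradict the openness of $\Phi$. ∎

## 3. The fundamental classes

### A cutoff function, and amenability

There is a nonnegative $\kappa\in C_c(W\times\mathbb R^d)$ with
$$\sum_{\varphi\in\Phi_w}\kappa(r\varphi,\sigma-c\varphi)^2=1\qquad(w\in W,\ \sigma\in\mathbb R^d).\tag{3.1}$$
To see this, start with a compactly supported function that is positive on $W_0\times\{|\sigma|\le R_0\}$. By (H1) its sum (3.1) is locally finite and positive. The sum is also invariant under $(s\varphi,\sigma)\mapsto(r\varphi,\sigma-c\varphi)$, so we may divide by its square root. Let $W_\kappa\subset W$ be the projection of $\operatorname{supp}\kappa$.

Choose $p_i\in X_i$ and $q_i\in Y_i$, and put $P=\{p_i\}$, $Q=\{q_i\}$. We write $p$ or $q$ for the base point in whichever rectangle is in use.

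**Lemma 3.1.** *$G$, $H$ and $\Phi$ are amenable.*

*Proof.* Take $f\ge0$ in $C_c(\mathcal C)$ with integral one, and put
$$m_t(\varphi)=t^{-d}\int f\big((\tau+c\varphi)/t\big)\,\kappa(r\varphi,\tau)^2\,d\tau .$$
By (3.1) and (F2), this is a probability measure on each $\Phi_w$, with $O(t^d)$ atoms.

Define $m_t(g)=m_t(g,h)$ if there is $(g,h)\in\Phi$ with $s(h)\in Q$, and $m_t(g)=0$ otherwise. This is continuous on $G$ by (F1) and properness. It is a probability measure on each $G_x$. By (H3) and Lemma 2.2, $m_t(g)-m_t(gu^{-1})=o(t^{-d})$ at each atom $g$, uniformly for bounded $u$. Hence
$$\sum_g|m_t(g)-m_t(gu^{-1})|=2\sum_g\big(m_t(g)-m_t(gu^{-1})\big)_+\longrightarrow0$$
uniformly on compact sets. So $G$ is amenable, and by symmetry so is $H$. The same estimate for $m_t(\varphi)-m_t(\varphi\psi^{-1})$ treats $\Phi$. ∎

### The K-theory class

For $k\in C_c(\mathbb R^d)$ and $\psi\in\Phi$, let $J_k(\psi)$ be the operator on $L^2$ with kernel
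$$J_k(\psi)(\tau',\tau)=\kappa(r\psi,\tau')\,k(\tau'+c\psi-\tau)\,\kappa(s\psi,\tau).\tag{3.2}$$
This function of $\psi$ has compact support in the open set $\Phi\subset G\times H$. So it defines an element $j(k)\in A\otimes B\otimes\mathcal K(L^2)$.

Suppose $\Phi$ acts freely on a set, and consider an orbit $\Phi m_0$. By (3.1),
$$(V\xi)(\varphi m_0,\tau)=\kappa(r\varphi,\tau)\,\xi(\tau+c\varphi)\tag{3.3}$$
is an isometry $L^2\to\ell^2(\Phi m_0)\otimes L^2$. The entry of $V\lambda(k)V^*$ in row $\psi m$ and column $m$ is $J_k(\psi)$.

In the regular representation of $G\times H$, the element $j(k)$ is therefore a direct sum of operators $V\lambda(k)V^*$ and zero. So $j$ extends to a \*-homomorphism on $C^*(\mathbb R^d)$. Define
$$\delta=[j]\in KK(C^*(\mathbb R^d),A\otimes B)=KK_d(\mathbb C,A\otimes B).$$

### The K-homology class

A *chord* is an arrow $\omega=(g,h)\in\Phi$ with $r(g)\in P$ and $s(h)\in Q$. Put $x(\omega)=s(g)$ and $y(\omega)=r(h)$. Let $\Omega$ be the set of chords. By (F1), the maps $\omega\mapsto g^{-1}$ and $\omega\mapsto h$ embed $\Omega$ in $G_P$ and in $H_Q$.

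Let $L(a)$ and $R(b)$ be the compressions to $\ell^2(\Omega)$ of the regular representations of $A$ on $\ell^2(G_P)$ and of $B$ on $\ell^2(H_Q)$. Write $u\cdot\omega$ for the chord with $G$-component $gu^{-1}$, and $v\cdot\omega$ for the chord with $H$-component $vh$. These are the modifications by $(u,q)$ and $(v,p)$. Omitting undefined terms,
$$L(a)e_\omega=\sum_{s(u)=x(\omega)}a(u)\,e_{u\cdot\omega},\qquad R(b)e_\omega=\sum_{s(v)=y(\omega)}b(v)\,e_{v\cdot\omega}.$$
For $f\in C_0(\mathcal C)$, let $F_t(f)e_\omega=f(c(\omega)/t)e_\omega$.

**Proposition 3.2.** *The formula*
$$\Delta_t(f\otimes a\otimes b)=L(a)F_t(f)R(b)\qquad(t\ge1)$$
*defines an asymptotic morphism $C_0(\mathcal C)\otimes A\otimes B\to\mathcal K(\ell^2\Omega)$.*

Since $\mathcal C\cong\mathbb R^d$, this gives our class $\Delta\in KK_d(A\otimes B,\mathbb C)$. We use the following lemma here and in §4.

**Lemma 3.3.** *Let $E_1\le E_2\le\cdots$ be projections in a C\*-algebra $\mathcal Q$. Let $\theta_i:A_i\to\mathcal Q$, $i=1,2,3$, be bounded \*-preserving linear maps on C\*-algebras. Suppose the following hold for $a_i,a_i'$ in self-adjoint sets with dense span.*

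* *(i) For each $l$ there is $l'$ with $\theta_i(a_i)E_l=E_{l'}\theta_i(a_i)E_l$.*
* *(ii) $(\theta_i(a_ia_i')-\theta_i(a_i)\theta_i(a_i'))E_l=0$, and $[\theta_i(a_i),\theta_j(a_j)]E_l=0$ for $i\ne j$.*
* *(iii) $\theta_1(a_1)\theta_2(a_2)\theta_3(a_3)=\theta_1(a_1)\theta_2(a_2)E_l\theta_3(a_3)$ for some $l$.*

*Then the product $\theta_1\theta_2\theta_3$ defines a \*-homomorphism on the maximal tensor product.*

*Proof.* Represent $\mathcal Q$ faithfully. By (i), the closed span of the ranges of the $E_l$ reduces each $\theta_i$. By (ii), the restrictions to it are commuting representations. By (iii), the product vanishes on its orthogonal complement. ∎

*Proof of Proposition 3.2.* Fix increasing sequences of compact subsets of $X$, $Y$ and $\mathcal C$ whose interiors exhaust these spaces. The *$l$-th window at time $t$* consists of the chords for which $x(\omega)$, $y(\omega)$ and $c(\omega)/t$ lie in the $l$-th compact sets. It is finite, by properness and the discreteness of $r^{-1}(P)$.

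Given $t_n\to\infty$, call a sequence of chords *admissible* if it eventually lies in one fixed window at the times $t_n$.

Let $\mathcal Q$ be the algebra of bounded families of operators indexed by $t$, modulo those tending to zero in norm. Let $E_l$ be the family of projections onto the $l$-th window. We apply Lemma 3.3 to $L,F,R$. Take $f\in C_c(\mathcal C)$, and take $a,b$ compactly supported in open bisections $U_1,U_2$.

Each of the three operators has at most one nonzero entry in each row and column. So, arguing by contradiction, it is enough to test (i) and (ii) on admissible sequences of basis vectors $e_\omega$.

By (H3) and Lemma 2.2, for bounded $u,v$ the chords $u\cdot\omega$ and $v\cdot\omega$ eventually exist, are admissible, and have $c$-value $c(\omega)+o(t)$. This gives (i), the multiplicativity in (ii), and commutation with $F$.

Suppose $L(a)R(b)e_\omega$ or $R(b)L(a)e_\omega$ is nonzero along a subsequence. We may assume that $(x(\omega),y(\omega))$ converges. By (H3), the limit lies in $s(\operatorname{supp}a)\times s(\operatorname{supp}b)$. The two vectors are then
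$$a(\tilde u)b(v)\,e_{\tilde u\cdot(v\cdot\omega)}\qquad\text{and}\qquad a(u)b(\tilde v)\,e_{\tilde v\cdot(u\cdot\omega)},$$
with $\tilde u\sim u$ in $U_1$ and $\tilde v\sim v$ in $U_2$. Both chords equal the arrow given by Lemma 2.3. This proves (ii).

The intermediate chords in $L(a)F_t(f)R(b)$ satisfy $x(\omega)\in s(\operatorname{supp}a)$, $y(\omega)\in r(\operatorname{supp}b)$ and $c(\omega)/t\in\operatorname{supp}f$. This proves (iii) and shows that the product has finite rank. It is norm continuous in $t$. ∎

## 4. Proof of duality

Represent $A$ faithfully on $\ell^2(G)=\bigoplus_x\ell^2(G_x)$. Call the elements of $G\times H_Q$ *sites*, and regard $G\times\Omega$ as a set of sites. We work on $\ell^2(G\times H_Q)\otimes L^2$, viewing operators as matrices indexed by sites.

Let $\Pi$ be the projection onto $G\times\Omega$. The operators $L(a)$ and $F_t(f)$ act on the chord coordinate, and by zero off $G\times\Omega$. Let $J(k)$ be the image of $j(k)$. Its entry in row $\psi m$ and column $m$ is $J_k(\psi)$, where $\Phi$ acts on sites by left multiplication.

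The product $\delta\otimes_B\Delta$ is the composite of $j$ with $\mathrm{id}\otimes\Delta_t$. So it is represented by the asymptotic morphism
$$f\otimes k\otimes a\longmapsto L(a)F_t(f)J(k)\Pi\tag{4.1}$$
from $C_0(\mathcal C)\otimes C^*(\mathbb R^d)\otimes A$ to $A\otimes\mathcal K(\ell^2(H_Q)\otimes L^2)$. We will deform it to the Bott class tensored with $\mathrm{id}_A$.

### Step 1: coordinates

For $\varphi=(g,h)\in\Phi$ and $\eta\in G$ with $s(\varphi)=(r(\eta),q)$, write
$$[\varphi,\eta]=(g\eta,h).$$
By (F1), the sites of this form are an open set on which $(\varphi,\eta)$ are unique continuous coordinates. We have $\psi[\varphi,\eta]=[\psi\varphi,\eta]$.

The $l$-th window of sites consists of the $(\gamma,\omega)$ such that $\omega$ is in the $l$-th window, $r(\gamma)$ is in the $l$-th compact subset of $X$, and $(r(\gamma),y(\omega))\in W$. Define admissible sequences and the projections $E_l$ as before.

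**Lemma 4.1.**

1. *A sequence of sites is admissible if and only if it eventually has the form $[\varphi,\eta]$, where $\varphi$ has bounded endpoints and $c(\varphi)/t$ stays in a compact subset of $\mathcal C$. In that case $[\varphi,\eta]=(\gamma,\omega)$ with $x(\omega)\sim r(\eta)$ and $c(\omega)=c(\varphi)+o(t)$.*
2. *Suppose in addition that $u$ is bounded, $s(u)=r(\eta)$, $\tilde u\sim u$ and $s(\tilde u)=x(\omega)$. Then eventually*
$$(\gamma,\tilde u\cdot\omega)=[\varphi',u\eta],$$
*where $\varphi'$ is the past modification of $\varphi$ by $(u,q)$.*

*Proof.* The arrows $\omega=(g_0,h)$ and $\varphi=(g,h)$ are future modifications of each other with $v$ a unit. So (1) follows from (H3) and Lemma 2.2.

Write $\varphi'=(gu^{-1},h')$. Lemma 2.3 gives $(g_0\tilde u^{-1},h')\in\Phi$, and this is the chord $\tilde u\cdot\omega$. So both sites in (2) equal $(g\eta,h')$. ∎

### Step 2: spreading out the kernel

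Choose a continuous function $\rho(t)\ge1$ with $\rho(t)=o(t)$ such that
$$c(\varphi')-c(\varphi)=o(\rho(t))\tag{4.2}$$
for all sequences as in Lemma 4.1(2). This is possible by a diagonal argument. For each of countably many exhausting choices of compact data, Lemma 2.2(2) bounds the left side by a function that is $o(t)$. Countably many such functions are all $o(\rho)$ for a single $\rho=o(t)$.

For $z\in[0,1]$ put $\rho=\rho(t)^z$ and
$$\Theta_{t,z}(f\otimes k\otimes a)=L(a)F_t(f)J(k_\rho)\Pi .$$
This lies in $A\otimes\mathcal K$ for the same reason as (4.1), and it is norm continuous in $(t,z)$. At $z=0$ it is (4.1).

We claim that it is a homotopy of asymptotic morphisms. Apply Lemma 3.3 to $L$, $F$ and the homomorphism $k\mapsto J(k_\rho)$, using families that are indexed by $(t,z)$ and limits that are uniform in $z$. Take $f,k$ compactly supported, and $a$ compactly supported in an open bisection $U$. The conditions involving only $L$ and $F$ were checked in §3.

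If $J_{k_\rho}(\psi)\ne0$, then $\psi$ has endpoints in $W_\kappa$ and $c(\psi)=O(\rho)=o(t)$. By Lemma 4.1(1), multiplication by such arrows preserves admissibility. This proves (i).

The range of $J(k_\rho)$ is supported on sites with range in $W_\kappa$, which gives (iii). Taking adjoints in (i) shows that the factor $\Pi$ is redundant for large $t$.

For (ii) we use the Schur test in the following form:

> (S) A matrix with $O(\rho^d)$ nonzero entries in each row and column, all of norm $o(\rho^{-d})$ uniformly, has norm $o(1)$.

By (F2), $J(k_\rho)$ and its commutators with $F_t(f)$ and $L(a)$ have $O(\rho^d)$ nonzero entries in each row and column. So it suffices to estimate entries in an admissible sequence of columns $[\varphi,\eta]$. The kernels $J_{k_\rho}(\psi)$ are $O(\rho^{-d})$ and are supported in a fixed compact set of pairs $(\tau',\tau)$.

Two admissible sites joined by a nonzero entry of $J(k_\rho)$ have chords whose $c$-values differ by $o(t)$. So the entries of $[F_t(f),J(k_\rho)]$ are $o(\rho^{-d})$.

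Now consider an entry at which $L(a)J(k_\rho)$ or $J(k_\rho)L(a)$ is nonzero. Along a subsequence, $r(\eta)$ converges to a point of $s(\operatorname{supp}a)$, by Lemma 4.1(1). Let $u\in U$ have source $r(\eta)$. The row then has the form $[\psi'\varphi',u\eta]$, where $\psi\varphi$ is long, $c(\psi)=O(\rho)$, and $\psi'\varphi'$ is the modification of $\psi\varphi$ by $(u,q)$. For the first product this is Lemma 4.1(2). For the second, Lemma 4.1(2) gives $\psi'$, and we obtain $\psi\varphi$ by modifying $\psi'\varphi'$ by $(u^{-1},q)$.

By Lemma 4.1(2), the entries of the two products in this row are
$$(a(u)+o(1))\,J_{k_\rho}(\psi)\qquad\text{and}\qquad(a(u)+o(1))\,J_{k_\rho}(\psi').$$
By Lemma 2.2(1), the endpoints of $\psi$ and $\psi'$ are asymptotic and $c(\psi')-c(\psi)=o(\rho)$. By (3.2) and uniform continuity, the two entries differ by $o(\rho^{-d})$. This proves (ii), and with it the claim.

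### Step 3: the end of the homotopy

Now take $z=1$, so that $\rho=\rho(t)$. Define an isometry $V:\ell^2(G)\otimes L^2\to\ell^2(G\times H_Q)\otimes L^2$ by
$$(V\xi)([\varphi,\eta],\tau)=\kappa(r\varphi,\tau)\,\xi(\eta,\tau+c\varphi),$$
and by zero at all other sites.

By properness, $V$ maps $C_c(G\times\mathbb R^d)$ into $C_c(G\times H_Q\times\mathbb R^d)$. It also commutes with right translation by $G$. So it induces an isometry of Hilbert $A$-modules $A\otimes L^2\to A\otimes\ell^2(H_Q)\otimes L^2$.

Conjugation by $V$ sends the rank-one operator $\theta_{\xi,\xi'}$ to $\theta_{V\xi,V\xi'}$. It is thus a homomorphism between the algebras of compact operators of these modules. Under the stability isomorphisms its class is $1_A$, since its essential submodule is isomorphic to $A\otimes L^2$ through $V$.

Put
$$\Theta_t'(f\otimes k\otimes a)=V\big(a\otimes f(\cdot/t)\lambda(k_\rho)\big)V^*.$$
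We claim that $\Theta_{t,1}-\Theta_t'\to0$. Take $f,k,a$ as in Step 2.

The nonzero entries of $\Theta_t'$ are in columns $[\varphi_1,\eta]$ and rows $[\varphi_2,u\eta]$ with $u\in U$. Their kernels are
$$a(u)\,f\Big(\frac{\tau'+c\varphi_2}{t}\Big)\,\kappa(r\varphi_2,\tau')\,k_\rho(\tau'+c\varphi_2-\tau-c\varphi_1)\,\kappa(r\varphi_1,\tau).\tag{4.3}$$
By (F2) there are $O(\rho^d)$ of them in each row and column. Along any sequence of nonzero entries, $\varphi_2$ is long. Hence $\varphi_2=\varphi'$, where $\varphi$ is its modification by $(u^{-1},q)$.

A nonzero entry of $\Theta_{t,1}$ passes through an admissible intermediate site $[\varphi,\eta]=(\gamma,\omega)$. By Lemma 4.1, it too lies in a column $[\varphi_1,\eta]$ and a row $[\varphi',u\eta]$. In either case, the entry of $\Theta_{t,1}$ at this position has kernel
$$a(\tilde u)\,f\Big(\frac{c\omega}{t}\Big)\,\kappa(r\varphi,\tau')\,k_\rho(\tau'+c\varphi-\tau-c\varphi_1)\,\kappa(r\varphi_1,\tau).\tag{4.4}$$
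Here $\tilde u\sim u$, $r\varphi'\sim r\varphi$, and $c\omega-c\varphi'=o(t)$. Also $c\varphi'-c\varphi=o(\rho)$ by (4.2). So (4.3) and (4.4) differ by $o(\rho^{-d})$, and (S) proves the claim.

Dilation by $t$ conjugates $f(\cdot/t)\lambda(k_\rho)$ to $f\lambda(k_{\rho/t})$. The dilations form a strongly continuous path of unitaries, and $\rho/t\to0$. The inclusion $C_0(\mathcal C)\subset C_0(\mathbb R^d)$ is a KK-equivalence because $\mathcal C$ is open and convex. So (T2) gives
$$\delta\otimes_B\Delta=\pm1_A .$$

### Step 4: the other product

Apply this result to $(H,G,-c)$, with cutoff $\kappa(w,-\tau)$. Inversion identifies its chords with ours and exchanges $L$ and $R$. So its K-homology class is $\Delta$, with the factors flipped. Its homomorphism $j$ is unitarily equivalent to ours composed with $\sigma\mapsto-\sigma$, so its K-theory class is $\pm\delta$. Hence $\delta\otimes_A\Delta=\pm1_B$. This proves Theorem A(1). ∎

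## 5. Closed orbits and K-theory

We show that $\delta\otimes_{A\otimes B}\Delta=0$, using a form of Anosov's closing lemma.

Choose a bounded open set $W_1\subset W$ containing $W_\kappa$ and $(\mathrm{pr}_XW_0\times\mathrm{pr}_YW_0)\cap W$. Choose compact sets $M_X\supset P$ and $M_Y\supset Q$ with $\overline{W_1}\subset\operatorname{int}M_X\times\operatorname{int}M_Y$. Fix a closed ball $D\subset\mathcal C$.

Call $\varphi=(g,h)$ *almost closed* if its endpoints lie in $M_X\times M_Y$, $(s(g),r(h))\in W_1$, and $c(\varphi)\in[T,\infty)D$. Both endpoints then lie in one rectangle $X_i\times Y_i$. Put $N_X=M_X\cap X_i$ and $N_Y=M_Y\cap Y_i$.

For $T$ large, (H3) and Lemmas 2.2 and 2.3 give the following. For $x\in N_X$ and $y\in N_Y$ there are modifications $(g_x,h)$ and $(g,h_y)$ with $r(g_x)=x$ and $s(h_y)=y$. Moreover
$$\varphi_{x,y}=(g_x,h_y)\in\Phi .$$
The continuous maps $\alpha(x)=s(g_x)$ and $\beta(y)=r(h_y)$ send $N_X$ and $N_Y$ into their interiors. If $c(\varphi)\in tD$, then $c(\varphi_{x,y})\in tD'$ for a fixed closed ball $D'\subset\mathcal C$.

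Fix such a $T$, and call the family $\{\varphi_{x,y}\}$ the *box* of $\varphi$. By (F1), any member of a box determines the box. A box contains exactly one chord, namely $\varphi_{p,q}$.

**Lemma 5.1.** *The diameters of $\alpha^n(N_X)$ and $\beta^n(N_Y)$ tend to zero. Each box contains exactly one closed arrow, that is, one arrow with equal source and range.*

*Proof.* The arrow $\varphi_{x,y}$ goes from $(\alpha x,y)$ to $(x,\beta y)$. So
$$\varphi_{x,\beta^{n-1}y}\cdots\varphi_{\alpha^{n-2}x,\beta y}\,\varphi_{\alpha^{n-1}x,y}$$
goes from $(\alpha^nx,y)$ to $(x,\beta^ny)$, and its $c$-value lies in $ntD'$. Its $G$-component is independent of $y$, and its $H$-component is independent of $x$. The first statement follows from (H3) and the uniqueness of modifications. Hence $\alpha$ and $\beta$ have unique fixed points, which proves the second statement. ∎

Let $\mathrm{Per}$ be the set of closed arrows $\pi$ based in $W_1$ with $c(\pi)\in[T,\infty)D$. Sending $\pi$ to the chord $\omega(\pi)$ in its box is injective, and so defines an isometry $S:\ell^2(\mathrm{Per})\to\ell^2(\Omega)$. By (F3), only finitely many $\pi\in\mathrm{Per}$ have $c(\pi)$ in a given bounded set.

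The groupoid $\Phi_1=\Phi|_{W_1}$ acts on $\mathrm{Per}$ by conjugation, preserving $c$. Since $\Phi_1$ is amenable, this gives a representation $\varpi$ of $C^*(\Phi_1)\subset A\otimes B$. So for $t\ge T$,
$$\Xi_t(f\otimes e)=S\,f(c/t)\,\varpi(e)\,S^*$$
is a continuous family of *exact* \*-homomorphisms $C_0(\operatorname{int}D)\otimes C^*(\Phi_1)\to\mathcal K$.

**Lemma 5.2.** *On this algebra, $\Delta_t-\Xi_t\to0$.*

*Proof.* It suffices to take $f\in C_c(\operatorname{int}D)$ and $e=a\otimes b$, where $a,b$ are compactly supported in open bisections with $U_1\times U_2\subset\Phi_1$. Both operators have at most one nonzero entry in each row and column. For large $t$ they are supported in a fixed window.

Take an admissible sequence $\omega=(g_0,h_0)$ on which one of the operators is nonzero. Along a subsequence, $(x(\omega),y(\omega))$ converges to a point of $s(U_1\times U_2)\subset W_1$, and $c(\omega)/t$ converges to a point of $\operatorname{int}D$. So $\omega$ is almost closed. By (H3) and Lemma 2.2, the closed arrow $\pi=(g,h)$ in its box has base point and rescaled $c$-value with the same limits. Hence $\pi\in\mathrm{Per}$ and $\omega=\omega(\pi)$.

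Let $\psi=(u,v)\in U_1\times U_2$ have source $s(\pi)$. The two operators send $e_\omega$ to multiples of the basis vectors at
$$\tilde u\cdot(\tilde v\cdot\omega)\qquad\text{and}\qquad\omega(\psi\pi\psi^{-1}),$$
where $\tilde u\sim u$ in $U_1$ and $\tilde v\sim v$ in $U_2$. The coefficients have the same limit. It remains to show that these chords agree.

Write $\tilde v\cdot\omega=(g_1,\tilde vh_0)$. The arrow $(g_0,h)$ is a past modification of $\omega$, so Lemma 2.3 gives $(g_1,vh)\in\Phi$. Multiplying by $(\tilde u,v)^{-1}\in\Phi$ gives
$$(g_1\tilde u^{-1},vhv^{-1})\in\Phi .$$
This arrow has the $H$-component of $\psi\pi\psi^{-1}$, and $r(g_1)\in P$. So $\omega(\psi\pi\psi^{-1})$ has $G$-component $g_1\tilde u^{-1}$, as does $\tilde u\cdot(\tilde v\cdot\omega)$. ∎

*Proof of Theorem A(2).* The homomorphism $j$ takes values in $C^*(\Phi_1)\otimes\mathcal K$, and $C_0(\operatorname{int}D)\subset C_0(\mathcal C)$ is a KK-equivalence. By Lemma 5.2, $\delta\otimes_{A\otimes B}\Delta$ is represented by a \*-homomorphism
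$$C_0(\operatorname{int}D)\otimes C^*(\mathbb R^d)\cong C_0(\mathbb R^{2d})\longrightarrow\mathcal K .$$
Such a homomorphism factors through restriction to a closed discrete subset. It is therefore zero on $K_0$, since point evaluations on $C_0(\mathbb R^{2d})$ are null-homotopic.

By (T3) and (T4), the groups $K_0(A)$ and $K_1(A)$ are finitely generated and have equal rank. Duality and the UCT give
$$K_i(B)\cong\operatorname{Hom}(K_{i+d}(A),\mathbb Z)\oplus\operatorname{Ext}(K_{i+d+1}(A),\mathbb Z)\cong K_{i+d+1}(A).\qquad∎$$

*Proof of Theorem A(3).* We first show that $H$ is minimal. Let $y\in Y_i$ and $y'\in Y$. By (H1) there is a long sequence $(g_n,h_n)$ with $r(h_n)=y'$, and we may assume that $s(g_n)$ converges. Since $G$ is minimal, there are bounded $u_n$ with $s(u_n)=s(g_n)$ and $r(u_n)\in X_i$. The past modifications by $(u_n,y)$ give arrows of $H$ from $y$ to points converging to $y'$.

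Almost closed arrows exist. Indeed, let $\sigma_0$ be the centre of $D$, and choose $\varphi_m\in\Phi_w$ with range in $W_0$ and $|c(\varphi_m)-m\sigma_0|\le R_0$. Take $\varphi_{m'}\varphi_m^{-1}$, with $m'-m$ large and both ranges in the same rectangle.

For such an arrow, $\alpha$ is injective by (H2). On $\operatorname{int}N_X$ it is implemented by the open bisection $\{g_x^{-1}\}$. Its fixed point $x_*$ is not isolated. Otherwise $g_{x_*}$ would be a unit by effectiveness, and then so would the closed arrow by (H2), although its $c$-value is nonzero.

By Lemma 5.1, every small open neighbourhood $O$ of $x_*$ therefore satisfies $\alpha^n(\overline O)\subsetneq O$ for large $n$. By minimality, $G$ is locally contracting. By symmetry so is $H$. Now apply (T3), (T5) and part (2). ∎

## 6. Proofs of Theorems B and C

### Replacing a quasi-cocycle by a cocycle

A *quasi-cocycle* is a function $\nu:\Phi\to\mathbb R$ for which there is a constant $C$ such that $|\nu(\psi\varphi)-\nu(\psi)-\nu(\varphi)|\le C$, and every arrow has a neighbourhood on which $\nu$ varies by at most $C$.

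**Lemma 6.1.** *Let $\nu$ be a quasi-cocycle on an étale groupoid $\Phi$ with unit space $W$. Suppose that sets of arrows with bounded endpoints and bounded $\nu$ are bounded, and that $\nu$ satisfies the second half of (H1). Then there is a continuous homomorphism $c:\Phi\to\mathbb R$ satisfying (H1), such that $c\to\pm\infty$ exactly when $\nu\to\pm\infty$.*

*Proof.* By a partition of unity, we may assume that $\nu$ is continuous. Let $\theta=\min(1,\max(0,\nu))$. Take $\chi\ge0$ in $C_c(W)$ with $\chi\ge1$ on $W_0$. Define
$$c(\varphi)=\sum_{\alpha\in\Phi_{s(\varphi)}}\chi(r\alpha)\,\big(\theta(\varphi\alpha^{-1})-\theta(\alpha^{-1})\big).$$
In a nonzero term, $\nu(\alpha)$ is within a constant of the interval between $0$ and $\nu(\varphi)$. So the sum is locally finite and $c$ is continuous. Reindexing by $\alpha\mapsto\alpha\varphi^{-1}$ gives $c(\psi\varphi)-c(\varphi)=c(\psi)$.

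Suppose $\nu(\varphi)\ge0$. The bracket equals one when $\nu(\alpha)$ lies in that interval, away from its ends. The counting bound (F2), which holds equally for $\nu$, and the second half of (H1) give
$$C_1^{-1}\nu(\varphi)-C_1\le c(\varphi)\le C_1\nu(\varphi)+C_1 .$$
Negative $\nu$ is handled by inversion. This proves properness and the last assertion.

Finally, choose $\alpha_m\in\Phi_w$, $m\in\mathbb Z$, with range in $W_0$ and $\nu(\alpha_m)=m+O(1)$. Then $c(\alpha_m)\to\pm\infty$ as $m\to\pm\infty$, with uniformly bounded steps. This gives the second half of (H1). ∎

### Hyperbolic groupoids

We use Nekrashevych's structure theory [N1, Chapters 3–4], summarised in [N2, §2]. A Smale quasi-flow $\mathfrak F$ is a compactly generated Hausdorff groupoid of germs that preserves a local product structure. Over a compact set whose interior meets every orbit, it has the following properties.

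* **(N1)** There is a quasi-cocycle $\nu$ that is a quasi-isometry from each Cayley graph to $\mathbb R$, uniformly, and sets of arrows with bounded $\nu$ are bounded.
* **(N2)** Up to factors from a fixed compact set at its two ends, every arrow with $\nu\ge0$ is a product of germs from a compact set $\Sigma$. The set $\Sigma$ is covered by finitely many product maps $F_X\times F_Y$ between rectangles, with $F_X^{-1}$ and $F_Y$ uniform contractions.

Cover such a compact transversal by finitely many sufficiently small open rectangles $X_i\times Y_i$. Let $\Phi$ be the pullback of $\mathfrak F$ to their disjoint union. The *Ruelle groupoids* $G$ and $H$ are the groupoids of germs generated by the two projections of the arrows of $\Phi$. The quasi-flow is *locally diagonal* if (H2) holds for sufficiently small rectangles.

* **(N3)** The Ruelle groupoids of a locally diagonal Smale quasi-flow are hyperbolic, and in particular Hausdorff. If $\mathfrak G$ is a minimal hyperbolic groupoid, then $\partial\mathfrak G\rtimes\mathfrak G$ is a locally diagonal Smale quasi-flow, with Ruelle groupoids equivalent to $\mathfrak G$ and $\mathfrak G^\top$.

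*Proof of Theorem B.* The germ of a product map is a pair of germs, so $\Phi$ is an open subgroupoid of $G\times H$. Property (N1) and Lemma 6.1 give (H1), and (H2) is local diagonality. Take $\mathcal C=(0,\infty)$.

First we prove (H3)(a) when the $u_n$ are units. Factor a long arrow as in (N2). By the Lebesgue number lemma, each factor extends to a product map on a ball of fixed radius. If the rectangles are small, the successive images of the plaque $\{s(g_n)\}\times Y_i$ stay in these balls, and their diameters decay geometrically.

So the composite is defined along the whole plaque, with the same germ in the $X$-direction. The image of the plaque has diameter tending to zero. Since the original ranges stay in a compact subset of $W$, the image eventually lies in the same rectangle. The germ at $(s(g_n),y_n)$ is the required modification.

For such data, the proof of Lemma 2.2 uses only this case of (H3). So these modifications are again long.

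For general $u_n$, it suffices to treat subsequences with $u_n\to u$. The arrow $u$ is a product of $G$-components of finitely many arrows $\psi_l\in\Phi$. By openness, $u_n$ is eventually the product of the $G$-components of arrows $\psi_{l,n}\to\psi_l$.

Use the unit case to move the source of our arrow to $s(\psi_{1,n})$, and multiply on the right by $\psi_{1,n}^{-1}$. Repeat for each $l$, and finally move the $Y$-coordinate of the source to $y_n$. Each of these finitely many steps keeps the sequence long and moves its range by $o(1)$. This proves (H3)(a), and (b) is symmetric.

Groupoids of germs are effective, so Theorem B follows from Theorem A, (N3) and (T3). ∎

### Boundary actions

Let a countable group $\Gamma$ act on a compact metrisable space $Z$. Let $O\subset Z\times Z$ be open and invariant, with both projections onto. Suppose $\Gamma\ltimes O$ has a cocycle $c$ satisfying (H1), and that every long sequence $(\gamma_n,(x_n,y_n))$ has the following property:

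> (∗) If $(x_n,y_n')$ is bounded in $O$, then $\gamma_ny_n'\sim\gamma_ny_n$. If $(x_n',\gamma_ny_n)$ is bounded in $O$, then $\gamma_n^{-1}x_n'\sim x_n$.

Choose finitely many open rectangles $X_i\times Y_i\subset O$ that cover the compact set in (H1), with $\bigcup X_i=\bigcup Y_i=Z$. Let $G$ and $H$ be the pullbacks of $\Gamma\ltimes Z$ to $\bigsqcup X_i$ and $\bigsqcup Y_i$. Both are equivalent to $\Gamma\ltimes Z$. Let $\Phi$ consist of the pairs of arrows over $W$ that have the same group element.

Then $\Phi$ is open, and (H1) and (H2) are immediate. If $u_n$ has group element $\zeta_n$, then (H3)(a) is (∗) applied to the translate by $\zeta_n^{-1}$ of the new source. Part (b) is the same. So $(G,H)$ is a hyperbolic pair.

*Proof of Theorem C(1).* Take $Z=\partial\Gamma$, let $O$ be the set of distinct pairs, and put
$$\nu(\gamma,(x,y))=\limsup_{z\to x}\big(d(1,z)-d(\gamma^{-1},z)\big).$$
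This is the Busemann quasi-cocycle. Arrows have bounded endpoints exactly when $1$ and $\gamma^{-1}$ stay within a bounded distance of a geodesic from $y$ to $x$. In that case $\nu$ is their signed distance along it, up to a bounded error. So Lemma 6.1 applies.

In (∗), the geodesics $(y_n,x_n)$ and $(y_n',x_n)$ stay uniformly close from a bounded point onward, in the direction of $x_n$. The points $\gamma_n^{-1}$ move off to infinity along this common part. Translating by $\gamma_n$ shows that the Gromov product of $\gamma_ny_n$ and $\gamma_ny_n'$ tends to infinity. The second half of (∗) is symmetric. ∎

*Proof of Theorem C(2).* Let $O$ be the set of pairs of opposite chambers, and let $\mathcal C$ be the open Weyl chamber. We use three standard facts.

* Each $(x,y)\in O$ spans a unique maximal flat $F(x,y)$. A subset of $O$ is bounded exactly when its flats meet a fixed ball.
* The vector-valued Busemann function $b_x(o,o')\in\mathbb R^d$ is continuous, additive, $\Gamma$-invariant, and bounded by $d(o,o')$. For $o\in F(x,y)$, the map $b_x(o,\cdot)$ is an isometry $F(x,y)\to\mathbb R^d$ taking the sector towards $x$ to $\overline{\mathcal C}$.
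* Two flats $F(x,y)$ and $F(x,y')$ approach each other deep inside the sector towards $x$, uniformly for bounded pairs. In a building they coincide there. In a symmetric space this is the contraction of the unipotent radical by the Weyl chamber.

Fix a point $o$ and put $c(\gamma,(x,y))=b_x(o,\gamma^{-1}o)$. This is a continuous cocycle. On arrows with bounded endpoints, $|c|=d(o,\gamma o)+O(1)$. So properness and cocompactness of the action give (H1).

For a long sequence, $\gamma_n^{-1}o$ stays near $F(x_n,y_n)$ and moves deep into the sector towards $x_n$. Hence $\gamma_nF(x_n,y_n)$ and $\gamma_nF(x_n,y_n')$ become arbitrarily close on larger and larger balls about $o$. They share the chamber $\gamma_nx_n$, so their opposite chambers are asymptotic. This and the symmetric argument prove (∗). The statement for even $d$ follows from Theorem A(2). ∎

### Flows

*Proof of Theorem C(3).* Let $f_t$ be a Smale flow [Po]. Use its local product structure to choose finitely many small cross-sections $X_i\times Y_i$, where $X_i$ and $Y_i$ are open pieces of local strong unstable and stable sets. Choose them so that every point flows into a fixed compact subset of their union in bounded time.

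Let $\Phi$ consist of the triples $(f_\tau w,\tau,w)$ with both endpoints in $W$, and put $c=\tau$. Then (H1) holds. The weak stable groupoid on the transversal $X$ is
$$G=\{(x',\tau,x):\operatorname{dist}(f_{t+\tau}x,f_tx')\to0\text{ as }t\to+\infty\},$$
with its usual étale topology given by local holonomy. Define $H$ on $Y$ in the same way, with $t\to-\infty$. The flow preserves the local product structure, so projecting along plaques embeds $\Phi$ as an open subgroupoid of $G\times H$.

If one component of an arrow is a unit, its endpoints lie in the same cross-section and $\tau$ is small. Hence $\tau=0$, which is (H2).

In (H3)(a), the orbits of the old and new sources are forward asymptotic after a bounded time shift, uniformly for bounded data. So when the old orbit reaches its range, the new one crosses the same stable plaque at distance $o(1)$. This crossing is the required modification. Part (b) is symmetric. Theorem A and the UCT finish the proof. ∎

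Taking suspensions recovers duality for Smale spaces, with no irreducibility assumption.

Finally, let $\Lambda$ be a finite $d$-graph with no sinks or sources. Let $X_v$ and $Y_v$ be the spaces of right-infinite and left-infinite paths at the vertex $v$. Then $W$ is the two-sided path space. Take $\Phi=\mathbb Z^d\ltimes W$, let $c$ be the degree of the shift, and let $\mathcal C=(0,\infty)^d$. The groupoids $G$ and $H$ are the path groupoids of $\Lambda$ and $\Lambda^{\mathrm{op}}$. Axioms (H1) and (H2) are immediate. Axiom (H3) holds because a modification changes a path of bounded degree at one end of a long path. So $C^*(\Lambda)$ and $C^*(\Lambda^{\mathrm{op}})$ are dual in degree $d$. For $d=1$ this gives the graph duality of [RRS] without their assumption on Watatani indices.
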